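\documentclass[11pt,leqno]{amsart}

\usepackage{amssymb,a4wide}
\usepackage[colorlinks=true]{hyperref}

\title{A quadratic Riemann-Roch formula for \'etale cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}
\newtheorem{propi}[thmi]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{num}[thm]{}
\newtheorem*{problem}{Problem}
\numberwithin{equation}{thm}

\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\Rep}{R}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
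\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\tw}{\mathrm{tw}}

\begin{document}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

\subsubsection*{Trace forms and Galois actions}

A finite separable extension $E/K$ gives rise to a quadratic form, its trace form, and to a Galois representation, its permutation module. Serre \cite{Se} expressed the Hasse-Witt invariant of the form in terms of the second Stiefel-Whitney class of the representation. Kahn \cite{Ka} extended the formula to all degrees, and Fr\"ohlich \cite{Fr} to twists by arbitrary orthogonal representations.

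Both objects have analogues for a smooth projective variety $X/K$ of even dimension $n=2m$. The permutation module becomes \'etale cohomology. The trace form becomes the cup product on $H^m(X,\Omega^m)$ or, up to hyperbolic planes, on $H^n_{dR}(X/K)$. Adjusting the rank by hyperbolic planes, one gets the \emph{quadratic Euler characteristic} $\chi(X/K)$ in the Grothendieck-Witt ring $\GW(K)$. Levine and Raksit \cite{LR} proved that this is the Euler characteristic of $X$ in motivic stable homotopy theory.

The rank and the signatures of $\chi(X/K)$ can be read off from the Galois action by the Lefschetz formula. So can its discriminant, by a theorem of Saito \cite{Sa1}; see also Pajwani and P\'al \cite{PP}. Saito \cite{Sa2} conjectured a formula for the next invariant, the Hasse-Witt class, and proved it in several cases. But these invariants classify quadratic forms only over fields for which $I^3(K)$ is torsion free. Higher Stiefel-Whitney classes do not fill the gap, even in dimension $0$ (see \ref{prop:sharp}). The general question is the following.

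\begin{problem}
Is the class $\chi(X/K)\in\GW(K)$ itself determined by the \'etale cohomology of $X$, and by which formula?
\end{problem}

When the middle Hodge cohomology is spanned by algebraic cycles, one can answer by Galois descent \cite[\S 8]{LR}. We know of no earlier answer beyond this case. We solve the problem in all even dimensions and all characteristics other than $2$. In odd dimensions $\chi(X/K)$ is hyperbolic, and there is nothing to ask.

\subsubsection*{The quadratic Riemann-Roch formula}

Let $\ell$ be an odd prime, invertible in $K$. We write $\GW_\ell(K)$ for the Grothendieck-Witt ring of orthogonal representations of the absolute Galois group $G_K$ over $\FF_\ell$. Our first result turns such representations into quadratic forms over $K$.

\begin{thmi}[see Theorem \ref{thm:Phi}]\label{thmi:Phi}
Assume $\ell\equiv\pm3 \pmod 8$. There is a unique family of ring morphisms
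$$
\Phi:\GW_\ell(K)\rightarrow\GW(K),
$$
natural in the field $K$, such that
$$
\Phi\big(\Ind_{G_E}^{G_K}(\sigma_a\otimes\qf u)\big)=\Tr_{E/K}\qf{ua}
$$
for $E/K$ finite separable, $a\in E^\times$ and $u\in\{1,2\}$. Here $\sigma_a$ is the quadratic character defined by $a$.
\end{thmi}

This formula computes $\Phi$ completely. Indeed, after an extension of odd degree, every orthogonal representation is a sum of such induced representations.

Put $H^q=H^q(X_{\bar K},\FF_\ell(m))$, and let $\Hyp(N)$ be the hyperbolic representation $N\oplus N^\vee$. The \emph{\'etale Euler characteristic} of $X$ is
$$
\chi_\ell(X)=\big[H^n,(-1)^m\cup\big]+\sum_{q<n}(-1)^q\,\Hyp(H^q)\ \in\ \GW_\ell(K).
$$

\begin{thmi}[see Theorem \ref{thm:main}]\label{thmi:main}
Assume $\ell\equiv\pm3\pmod 8$. For any field $K$ of characteristic prime to $2\ell$, and any smooth projective $K$-scheme $X$ of pure dimension $2m$, one has in $\GW(K)$:
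$$
\Phi\big(\chi_\ell(X)\big)=\qf{(-1)^m}\cdot\chi(X/K).
$$
\end{thmi}

One can always take $\ell=3$ or $\ell=5$. Thus every invariant of the de Rham form, such as the Arason invariant and its higher analogues, is a function of cohomology modulo a single prime. For example, suppose that $K$ contains an algebraically closed field and that $G_K$ acts trivially on $H^*(X_{\bar K},\FF_\ell)$. Then $H^n_{dR}(X/K)$ has an orthonormal basis (Corollary \ref{cor:level}).

The congruence on $\ell$ cannot be dropped.

\begin{propi}[see Proposition \ref{prop:sharp}]
If $\ell\equiv\pm1\pmod 8$, then $\chi(X/K)$ is not determined by $\chi_\ell(X)$. It is not even determined by $H^*(X_{\bar K},\ZZ_\ell)$ with its Galois action and its Poincar\'e pairing.
\end{propi}

\subsubsection*{Gysin maps, Todd classes and the splitting principle}

Our formula has a parallel in the work of D\'eglise and Fasel \cite{DF}. They view the form given by Serre duality as the value of a Gysin map in Grothendieck-Witt theory. They compute it by comparing this Gysin map with that of a second theory along a ring morphism, the Borel character. The defect of the comparison is a Todd class, and the splitting principle reduces its computation to bundles of rank two.

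Our formula compares the Gysin maps given by Poincar\'e duality and by Serre duality, with $\Phi$ in the role of the Borel character. The counterpart of their Todd class is the value of $\Phi$ on hyperbolic representations built from Tate twists and from symplectic representations. Quadratic reciprocity shows that it contributes no correction term. Since we do not construct $\Phi$ as a morphism of ring spectra, the theorems of \cite{DF} do not apply directly. We prove by degeneration that the defect behaves like a characteristic number, and then compute it by the splitting principle.

Several ideas are borrowed. The twisting of orthogonal representations is due to Serre and Fr\"ohlich. The link between forms over $\FF_3$ and forms over $\ZZ[1/2]$ is familiar in hermitian K-theory \cite{BK}. Double point degenerations are the relations of Levine and Pandharipande \cite{LP}. Their effect on $\chi(X/K)$ is a case of the conductor formulas studied in \cite{LPS}, and residues at nodal fibres appear in \cite{Sa2}. Our last step replaces resolution of singularities by a divisibility argument on the Hilbert square. It is modelled on Quillen's use of power operations \cite{Qu} and on Rost's degree formula \cite{Me}.

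\subsubsection*{Plan of the article}

Section 1 constructs $\Phi$ and uses only the arithmetic of quadratic forms. Section 2 defines the defect of the formula and computes it for projective bundles and quadrics. Section 3 studies the defect in families. Section 4 proves that it vanishes, and ends with examples.

\section*{Notations}

Except in \ref{prop:sharp}, we fix a prime $\ell\equiv\pm3\pmod 8$, so that $2$ is not a square modulo $\ell$. We put $\FF=\FF_\ell$ and $A=\ZZ[1/2]$. Base fields have characteristic prime to $2\ell$. Galois representations are continuous and finite dimensional, and $\kappa$ is the cyclotomic character modulo $\ell$. A \emph{variety} is a smooth projective scheme of pure dimension, possibly disconnected or empty. The bundle $\PP(E)$ parametrizes lines in $E$.

We write $\W(K)$ for the Witt ring, $I(K)$ for its fundamental ideal, and $h=\qf{1,-1}$. The following facts can be found in \cite{Sch}.
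\begin{enumerate}
\item[(W1)] An element of $\GW(K)$ is determined by its rank and its Witt class. The map $\W(K)\to\W(L)$ is injective if $L/K$ has odd degree or is purely transcendental.
\item[(W2)] One has $\W(K((t)))=\W(K)\oplus\qf t\W(K)$. We call the second component the \emph{residue}. A class in $\W(K(t))$ whose residues vanish at all closed points of the affine line comes from $\W(K)$.
\item[(W3)] One has $\bigcap_j I^j(K)=0$.
\end{enumerate}

\section{From Galois representations to quadratic forms}

\subsection{Recollections on orthogonal representations}

\begin{num}
Let $\Rep_\ell(K)$ be the Grothendieck ring of representations of $G_K$ over $\FF$. An \emph{orthogonal representation} is a representation with an invariant non-degenerate symmetric bilinear form. The group $\GW_\ell(K)$ is generated by their isometry classes, subject to the relations
$$
[V\perp V']=[V]+[V'],\qquad [V]=[N^\perp/N]+[\Hyp(N)],
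$$
where $N\subset V$ is any stable totally isotropic subspace. It is a ring under the tensor product.

The construction $\Hyp$ extends to a morphism $\Rep_\ell(K)\to\GW_\ell(K)$. Its image is an ideal, and we denote the quotient by $\W_\ell(K)$. If $V\perp(-V')$ contains a stable Lagrangian, then $V$ and $V'$ have the same class in $\W_\ell(K)$.
\end{num}

\begin{lm}\label{lm:inj}
An element of $\GW_\ell(K)$ is determined by its images in $\Rep_\ell(K)$ and in $\W_\ell(K)$.
\end{lm}

\begin{proof}
An element with both images zero has the form $\Hyp(y)$ with $y+y^\vee=0$. Duality permutes the basis of $\Rep_\ell(K)$ formed by the simple modules. Hence $y=z-z^\vee$ for some $z$, and $\Hyp(z)=\Hyp(z^\vee)$.
\end{proof}

\subsection{Lifting to definite lattices}

\begin{df}
A \emph{definite lattice} for a finite group $P$ is a free $A$-module $\Lambda$ of finite rank, with an action of $P$ and an invariant unimodular symmetric bilinear form which is positive definite over $\RR$. We say that $\Lambda$ is a \emph{lift} of the orthogonal representation $\Lambda/\ell$.
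\end{df}

\begin{prop}\label{prop:lift}
Let $V$ be an orthogonal representation over $\FF$ of a finite $2$-group $P$.
\begin{enumerate}
\item There is a lift of $V$ with an orthogonal basis, formed of vectors of square $1$ or $2$, on which $P$ acts by signed permutations.
\item Any two lifts of $V$ become $P$-equivariantly isometric over $\QQ$, and over $\FF_p$ for every odd prime $p$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) This is a case of the description of Sylow subgroups in \cite{CF}; we recall the count. Let $N=\dim V$. Either $V\simeq\qf{u,\dots,u}$ with $u\in\{1,2\}$, or $N$ is even and $V\simeq\qf{1,\dots,1,2}$. The signed permutations preserving this diagonal form make up a subgroup $B$ of $\mathrm O(V)$. Its order is $2^NN!$ in the first case and $2^N(N-1)!$ in the second.

Up to a power of $\ell$, the order of $\mathrm O(V)$ is
$$
2\prod_{i\leq k}(\ell^{2i}-1)\ \text{ if }N=2k+1,\qquad
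2(\ell^k-\epsilon)\prod_{i<k}(\ell^{2i}-1)\ \text{ if }N=2k,
$$
where $\epsilon$ is the Legendre symbol of $(-1)^k\det V$. Our congruence gives $v_2(\ell^{2i}-1)=3+v_2(i)$. It also shows that $v_2(\ell^k-\epsilon)$ is $2+v_2(k)$ in the first case and $1$ in the second. So $B$ has odd index, and the image of $P$ is conjugate to a subgroup of $B$. The same matrices act on $A^N$ and preserve the same diagonal form.

(2) Let $\Lambda$ and $\Lambda'$ be two lifts. As $\ell$ does not divide $|P|$, they have the same character. The primitive central idempotents of $\QQ[P]$ lie in $A[P]$ and are fixed by $g\mapsto g^{-1}$. They split both lattices orthogonally, so we may assume that one of them, say $e$, acts as the identity.

The centre $Z$ of $e\QQ[P]$ lies in $\QQ(\mu_{2^\infty})$, so it has a single dyadic place. Let $F$ be its maximal real subfield and put $R=\cO_F[1/2]$. The algebra $eA[P]$ is Azumaya over $\cO_Z[1/2]$, which is \'etale over $A$. Therefore the equivariant isometries from $\Lambda$ to $\Lambda'$ form a torsor $T$ over $R$, under a smooth group $U$ whose geometric fibres are orthogonal, symplectic or general linear groups. This torsor has a point over $R/\ell$ by assumption. It has a point at every real place, because two positive definite invariant forms on a real representation are equivariantly isometric.

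We claim that $T/U^\circ$ has a section. Otherwise $U$ is of orthogonal type, and $T/U^\circ$ defines a totally real quadratic extension $F'/F$, unramified outside $2$. The Galois closure of $F'$ over $\QQ$ is a totally real $2$-extension, unramified outside $2$. Its only quadratic subfield is $\QQ(\sqrt2)$, in which $\ell$ is inert. So its Galois group is cyclic and generated by the Frobenius at $\ell$. Then $\ell$ is inert in $F'$, which contradicts the existence of a point over $R/\ell$.

By Lang's theorem and Hensel's lemma, $T$ now has an integral point at every odd prime. This proves the assertion over $\FF_p$, and shows that $T$ has a point at every non-dyadic place of $F$.

Let $D$ be the endomorphism algebra of the simple $e\QQ[P]$-module. It carries a positive involution and is unramified at odd primes. If it is unramified at infinity as well, it equals $Z$ by reciprocity. By Albert's classification \cite[\S 21]{Mu}, $D$ is thus $F$, a CM field, or a totally definite quaternion algebra over $F$, with its standard involution. By Morita theory, our two forms correspond to hermitian forms over $D$. By Jacobson's theorem \cite[Ch.~10, \S 1]{Sch}, these are isometric as soon as the associated quadratic forms over $F$ are isometric. The latter are isometric at all places but one. Hence they have the same discriminant, and by Hilbert reciprocity the same Hasse invariant at the remaining place. We conclude by the Hasse-Minkowski theorem.
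\end{proof}

\subsection{The morphism $\Phi$}

\begin{num}\textit{Twists}.
Let $\Lambda$ be a definite lattice for a finite quotient of $G_K$. By Galois descent,
$$
\Lambda^\tw=(\Lambda\otimes_AK^{\mathrm{sep}})^{G_K}
$$
is a non-degenerate quadratic space over $K$, of the same rank as $\Lambda$. This construction commutes with orthogonal sums, tensor products and extensions of $K$. It depends only on $\Lambda\otimes_Ak$, where $k$ is the prime field of $K$. For $E$, $a$ and $u$ as in Theorem \ref{thmi:Phi}, one has
\begin{equation}\label{eq:ind}
\big(\Ind_{G_E}^{G_K}(\sigma_a\otimes\qf u)\big)^\tw=\Tr_{E/K}\qf{ua}.
\end{equation}
\end{num}

\begin{thm}\label{thm:Phi}
There is a unique family of ring morphisms $\Phi:\GW_\ell(K)\to\GW(K)$, natural in $K$, such that $\Phi(\Lambda/\ell)=\Lambda^\tw$ for every definite lattice $\Lambda$. It preserves the rank, and it is already determined by its values on the lattices in \eqref{eq:ind}.
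\end{thm}

\begin{proof}
Let $V$ be an orthogonal representation. If $G_K$ acts through a $2$-group, we put $\Phi(V)=\Lambda^\tw$ for a lift $\Lambda$. By Proposition \ref{prop:lift} this is well defined. It is natural in $K$ and compatible with sums and products.

In general, Sylow's theorem gives a separable extension $L/K$ of odd degree such that $G_L$ acts through a $2$-group. Let $x\in\W(L)$ be the class of $\Phi(V|_{G_L})$. By naturality, the pullbacks $p_1^*x$ and $p_2^*x$ to $L\otimes_KL$ agree. We descend $x$ as in \cite{Ro}. There is a linear form $s:L\to K$ whose Scharlau transfer satisfies $s_*\qf1=\qf1$ in $\W(K)$. Base change and the projection formula give
$$
(s_*x)_L=(s\otimes1)_*\,p_1^*x=(s\otimes1)_*\,p_2^*x=x.
$$
By (W1), there is thus a unique class $\Phi(V)\in\GW(K)$ which restricts to $\Phi(V|_{G_L})$.

For any extension $K'/K$, the algebra $L\otimes_KK'$ has a factor of odd degree over $K'$. Hence $\Phi(V)$ does not depend on $L$ and is natural in $K$. The remaining identities can be checked after an extension of odd degree, that is, for $2$-groups. For the second relation defining $\GW_\ell(K)$, Maschke's theorem then gives $V\simeq N^\perp/N\perp\Hyp(N)$. The others follow from the construction. Uniqueness follows from (W1) and Proposition \ref{prop:lift}(1).
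\end{proof}

\begin{rem}
The morphism $\Phi$ does not send hyperbolic representations to hyperbolic forms. For $\ell=3$, it sends the trivial representation $\qf{1,-1}=\qf{1,2}$ to the form $\qf{1,2}$. This is why we work with $\GW_\ell$ rather than $\W_\ell$.
\end{rem}

\section{The defect of the Riemann-Roch formula}

\subsection{The two Euler characteristics}

\begin{num}\label{num:chi}
Let $X/K$ be a variety of dimension $n=2m$, with Euler number $e(X)$. In \'etale and in Hodge cohomology, we normalize cup products and traces so that they extend the intersection pairing on cycles. For Hodge cohomology this differs from any other usual convention by a sign depending only on $n$.

We define $\chi(X/K)\in\GW(K)$ as the element of rank $e(X)$ whose Witt class is that of $H^m(X,\Omega^m)$. For instance, $\chi(\PP^n/K)=\qf1+mh$. Over a perfect field this is the motivic Euler characteristic \cite[Th.~1.3]{LR}. Its Witt class is also that of $H^n_{dR}(X/K)$, because the Hodge to de Rham spectral sequence is compatible with duality \cite[\S 2]{Sa2}. We use these two facts only to interpret our results.

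The class $\chi_\ell(X)$ was defined in the introduction. By Poincar\'e duality and Lemma \ref{lm:inj}, it is characterized by its two images
$$
\sum_q(-1)^q[H^q(X_{\bar K},\FF(m))]\in\Rep_\ell(K),\qquad
[H^n(X_{\bar K},\FF(m)),(-1)^m\cup]\in\W_\ell(K).
$$
\end{num}

\begin{df}
The \emph{defect} of $X$ is
$$
\delta(X)=\Phi(\chi_\ell(X))-\qf{(-1)^m}\chi(X/K).
$$
It has rank $0$, and we regard it as an element of $I(K)\subset\W(K)$.
\end{df}

The defect is additive for disjoint unions and commutes with extensions of $K$. By \eqref{eq:ind}, it vanishes in dimension $0$.

\subsection{Tate twists and symplectic representations}

We put $d=2$ if $\ell\equiv3\pmod 8$, and $d=1$ if $\ell\equiv5\pmod8$. Then $-d$ is a square modulo $\ell$, so that $\Phi\qf{-1}=\qf d$.

\begin{prop}\label{prop:tate}
For any integer $j$, one has $\Phi(\Hyp\FF(j))=\qf{(-1)^j}\cdot\qf{1,d}$.
\end{prop}

\begin{proof}
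We may assume that $K$ is a prime field. Let $\kappa'$ be the $2$-primary part of $\kappa^j$. The two characters agree over an extension of odd degree, so we may replace $\kappa^j$ by $\kappa'$.

Equip $\mathfrak o=A[\sqrt{-d}]$ with its norm form $\qf{1,d}$. One has $\mathfrak o/\ell=\FF\times\FF$. The first projection identifies the roots of unity of $\mathfrak o$ with the $2$-Sylow subgroup of $\FF^\times$. So $\kappa'$ defines an action on $\mathfrak o$ by multiplication, and this definite lattice lifts $\Hyp(\kappa')$. Its twist is a hermitian space of rank one over $\mathfrak o\otimes K$, hence of the form $\qf\lambda\cdot\qf{1,d}$. Over a finite field, binary forms are classified by their discriminant, and we are done.

Let $K=\QQ$. At a prime $p\nmid2\ell$ the twist is unramified, so it contains a unimodular hermitian lattice, and $\lambda$ is a local norm from $\QQ(\sqrt{-d})$. The same holds at $\ell$, which splits. Complex conjugation acts on $\mathfrak o$ by $(-1)^j$, so $\lambda$ has sign $(-1)^j$. Thus $(-1)^j\lambda$ is a local norm at every place other than $2$. By reciprocity and Hasse's norm theorem, it is a global norm.
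\end{proof}

\begin{prop}\label{prop:symp}
Let $M$ be a symplectic space over $\FF$ on which $G_K$ acts by similitudes, with multiplier $\kappa^j$ for an odd integer $j$. Then $\Phi(\Hyp M)$ is hyperbolic.
\end{prop}

\begin{proof}
By (W1), we may assume that $G_K$ acts on $M$ and on $\FF(1)$ through $2$-groups. Let $U=\FF\oplus\FF(-j)$, with the determinant as symplectic form. Then $\Hyp(M)\simeq M\otimes U$.

Choose a $2$-Sylow subgroup of $\mathrm{GL}(U)$ containing the image of $G_K$, and let $Q$ be its intersection with $\mathrm{SL}(U)$. Since $\ell\equiv\pm3\pmod8$, the group $Q$ is the quaternion group of order $8$. It acts on $M\otimes U$ by isometries and is normalized by $G_K$. So $Q$ and the image of $G_K$ generate a $2$-group. Let $\Lambda$ be a lift of $M\otimes U$ for this group.

The central involution $z$ of $Q$ acts on $\Lambda$ by $-1$. Hence $\Lambda$ is a module over the quaternion algebra $\cH=A[Q]/(1+z)$, and its form $b$ satisfies $b(ax,y)=b(x,\bar ay)$. The group $G_K$ acts compatibly on $\cH$, by conjugation on $Q$. Therefore $\Lambda^\tw$ is a module over a quaternion $K$-algebra $\cH^\tw$ and satisfies the same identity. The algebra $\cH^\tw$ does not depend on $M$.

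Take first $M=\FF\oplus\FF(j)$. By Proposition \ref{prop:tate}, $\Lambda^\tw=\qf{1,d,-1,-d}$ is isotropic of rank $4$. If $\cH^\tw$ were a division algebra, $\Lambda^\tw$ would be similar to its norm form, which is anisotropic. So $\cH^\tw$ is split, and it contains an idempotent $e$ with $\bar e=1-e$. For any $M$, the decomposition $\Lambda^\tw=e\Lambda^\tw\oplus\bar e\Lambda^\tw$ is then a sum of two totally isotropic subspaces.
\end{proof}

\subsection{Projective bundles and quadrics}

\begin{prop}\label{prop:bundle}
Let $P=\PP(E)$ be a projective bundle of relative dimension $r$ over a variety $Z$, with $\dim P=n=2m$. If $r$ is odd, then $\delta(P)=0$. If $r$ is even, then $\delta(P)=\qf{(-1)^{r/2}}\delta(Z)$.
\end{prop}

\begin{proof}
Let $\xi$ be the class of $\cO(1)$. In both theories, the cohomology of $P$ is $\bigoplus_{i=0}^r\xi^iH^*(Z)$. In the middle cohomology, the summands with $i<r/2$ span a totally isotropic subspace, whose orthogonal is spanned by those with $i\leq r/2$.

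Suppose that $r$ is odd, and write $\dim Z=2k-1$. The subspace above is a Lagrangian, so $\chi(P/K)$ is hyperbolic and $\chi_\ell(P)$ vanishes in $\W_\ell(K)$. Put $N=\sum_q(-1)^q[H^q(Z_{\bar K},\FF(k))]$. By Poincar\'e duality, $N$ is a difference of symplectic representations with multiplier $\kappa$. In particular $N(j)^\vee=N(-j-1)$, and Lemma \ref{lm:inj} gives
$$
\chi_\ell(P)=\sum_{j=0}^{(r-1)/2}\Hyp(N(j)).
$$
The multiplier of $N(j)$ is $\kappa^{2j+1}$. By Proposition \ref{prop:symp}, $\Phi(\chi_\ell(P))$ is hyperbolic.

Suppose that $r=2s$. The middle form of $P$ is then Witt equivalent to that of $Z$. So $\chi(P/K)=\chi(Z/K)$ in $\W(K)$, and $\chi_\ell(P)=\chi_\ell(Z)\chi_\ell(\PP^r)$ by Lemma \ref{lm:inj}. Moreover
$$
\chi_\ell(\PP^r)=\qf{(-1)^s}+\sum_{j=1}^s\Hyp\FF(j).
$$
By Proposition \ref{prop:tate}, two consecutive terms of the sum have a hyperbolic image under $\Phi$. The Witt class of $\Phi(\chi_\ell(\PP^r))$ is therefore $\qf1$ if $s$ is even, and $\qf d+\qf{-1,-d}=\qf{-1}$ if $s$ is odd. The formula follows.
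\end{proof}

\begin{lm}\label{lm:quadric}
Let $n=2m\geq2$. All smooth quadrics of dimension $n$ over $K$ have the same defect, and it comes from the prime field.
\end{lm}

\begin{proof}
Let $Q$ be such a quadric, with hyperplane class $\xi$, and let $Q_0$ be the split one. Let $\lambda$ be the difference of the classes of the two families of $m$-planes on $Q_{\bar K}$. The group $G_K$ acts on $\lambda$ by a quadratic character $\sigma_a$. In both theories, the middle cohomology of $Q_{\bar K}$ has the orthogonal basis $(\xi^m,\lambda)$, with squares $2$ and $2(-1)^m$. The other cohomology groups do not depend on $Q$. Hence
$$
\chi_\ell(Q)-\chi_\ell(Q_0)=\sigma_a\otimes\qf2-\qf2,\qquad
\qf{(-1)^m}\big(\chi(Q/K)-\chi(Q_0/K)\big)=\qf{2a}-\qf2.
$$
By \eqref{eq:ind}, $\delta(Q)=\delta(Q_0)$.
\end{proof}

\section{The defect in families}

\subsection{Double point degenerations}

\begin{num}\label{num:dp}
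Let $O=K[[t]]$. Let $\cX$ be a regular scheme, projective and flat over $O$, of relative dimension $n=2m$. Assume that its closed fibre $X_0$ is reduced and is the union of two varieties $X_1$ and $X_2$, meeting transversally along a variety $D$. We allow $D$ or $X_2$ to be empty. Near $D$, the scheme $\cX$ is \'etale locally given by $xy=t$ in coordinates $x,y,z_1,\dots,z_{n-1}$. Its generic fibre $X_\eta$ is smooth.

We will use twice the following remark. Let $V$ be a quadratic space and $\alpha:C\to V$ a linear map, with adjoint $\alpha^*:V\to C^\vee$. If the sequence $C\to V\to C^\vee$ is exact, then the image of $\alpha$ is a Lagrangian.
\end{num}

\begin{lm}\label{lm:coh}
One has $\chi(X_\eta)=\chi(X_1)+\chi(X_2)$ in $\W(K((t)))$.
\end{lm}

\begin{proof}
Let $\cE_O$ be the sheaf of relative logarithmic $m$-forms on $\cX$, and $\cE$ its restriction to $X_0$. It is locally free, and the wedge product is a perfect pairing on $\cE_O$ with values in the relative dualizing sheaf. Put $M^i=H^i(\cX,\cE_O)$. Grothendieck duality gives an exact sequence
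$$
0\to\Ext^1(M^{m+1},O)\to M^m\to\Hom(M^m,O)\to0.
$$
Let $T\subset M^m$ be the torsion submodule. Then $M^m/T$ is a unimodular lattice in $H^m(X_\eta,\Omega^m)$.

Consider the subspaces $T/t\subset M^m/t\subset H^m(X_0,\cE)$. They are orthogonal to each other. The codimension of $M^m/t$ is the dimension of the $t$-torsion of $M^{m+1}$, which equals $\dim T/t$. So $(T/t)^\perp=M^m/t$. A unimodular form over $O$ is extended from its reduction. Hence $\chi(X_\eta)$ has the Witt class of $H^m(X_0,\cE)$.

Now put $\cN=\Omega^m_{X_1}\oplus\Omega^m_{X_2}$. We view $\cE$ and $\cN$ as subsheaves of $j_*\Omega^m$, where $j$ is the inclusion of $X_0-D$. Both are self-dual for the wedge product with values in $\omega_{X_0}$. Work locally near $D$, and write
$$
\cO=\cO_{X_0},\qquad \tilde\cO=\cO_{X_1}\oplus\cO_{X_2},\qquad \mathfrak c=(x,y)\subset\cO.
$$
Let $B$ be the span of the $m$-fold products of the $dz_i$. Let $B'$ be the span of the $(m-1)$-fold products, multiplied by $dx/x=-dy/y$. The wedge product vanishes on $B$ and on $B'$, and pairs them perfectly. One has
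\begin{align*}
\cE&=\cO B\oplus\cO B', & \cN&=\tilde\cO B\oplus\mathfrak cB',\\
\cE\cap\cN&=\cO B\oplus\mathfrak cB', & \cE+\cN&=\tilde\cO B\oplus\cO B'.
\end{align*}
The $\cO$-modules $\mathfrak c$ and $\tilde\cO$ are maximal Cohen-Macaulay and dual to each other. So $\cC=\cE\cap\cN$ is maximal Cohen-Macaulay, with dual $\cE+\cN$.

Take the cohomology of $0\to\cC\to\cE\oplus\cN\to\cE+\cN\to0$, where the last map is the difference. Serre duality on $X_0$ turns it into an exact sequence
$$
H^m(\cC)\to H^m(\cE)\perp\big(-H^m(\cN)\big)\to H^m(\cC)^\vee,
$$
in which the two maps are adjoint. Hence $H^m(\cE)$ and $H^m(\cN)$ are Witt equivalent.
\end{proof}

\begin{lm}\label{lm:et}
One has $\chi_\ell(X_\eta)=\chi_\ell(X_1)+\chi_\ell(X_2)-\chi_\ell(D\times\PP^1)$ in $\GW_\ell(K((t)))$.
\end{lm}

\begin{proof}
Let $\Psi$ be the complex of nearby cycles of $\FF$ on the geometric fibre $\bar X_0$. We use the following facts \cite[\S\S 3--4]{Il}. Its cohomology is that of $X_{\bar\eta}$. Its non-zero cohomology sheaves are $\FF$ in degree $0$ and $\FF_D(-1)$ in degree $1$, and inertia acts trivially on them. Finally $\Psi$ is self-dual, compatibly with Poincar\'e duality on $X_{\bar\eta}$.

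The first two facts prove the formula in $\Rep_\ell(K((t)))$. The class $\chi_\ell(D\times\PP^1)$ is hyperbolic. By Lemma \ref{lm:inj}, it remains to compare the Witt classes of
$$
V=H^n(X_{\bar\eta},\FF(m))\qquad\text{and}\qquad V'=H^n(\bar X_1\sqcup\bar X_2,\FF(m)).
$$

Let $\cK$ be the dualizing complex of $\bar X_0$, normalized so that it restricts to $\FF$ on the smooth locus. Let $\DD=R\mathcal Hom(-,\cK)$. Put $\cN=\FF_{X_1}\oplus\FF_{X_2}$ and $\cS=\FF_D[-1]$, so that $\DD\Psi=\Psi$, $\DD\cN=\cN$ and $\DD\cS=\cS(-1)$. We work in the category of complexes which become perverse after a shift by $n$. It is abelian, of finite length, and stable under $\DD$. It contains $\cN$ and $\cS$, hence also $\FF$ and $\Psi$, and we have exact sequences
$$
0\to\FF\xrightarrow{a}\Psi\to\cS(-1)\to0,\qquad 0\to\cS\to\FF\xrightarrow{b}\cN\to0.
$$

A morphism $\FF\to\cK$ is a Borel-Moore class of top degree, so it is determined by its restriction to the smooth locus. Therefore $\DD a\circ a=\DD b\circ b$, and we get a complex
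$$
0\to\FF\xrightarrow{(a,b)}\Psi\oplus\cN\xrightarrow{(\DD a,-\DD b)}\cK\to0.
$$
The first map is a monomorphism because $a$ is one, and the second is an epimorphism by duality. In the Grothendieck group, $[\Psi]-[\FF]=[\cS(-1)]=[\cK]-[\cN]$. So the middle homology has length zero, and the complex is exact.

Taking cohomology, we obtain an exact sequence
$$
H^n(\bar X_0,\FF(m))\to V\perp(-V')\to H^n(\bar X_0,\FF(m))^\vee,
$$
in which the two maps are adjoint. The first one is Galois equivariant, so its image is a stable Lagrangian.
\end{proof}

\begin{prop}\label{prop:dp}
In the situation of \ref{num:dp}, $\delta(X_\eta)$ is the image of $\delta(X_1)+\delta(X_2)\in\W(K)$. In particular, its residue is zero.
\end{prop}

\begin{proof}
Combine the two lemmas with the naturality of $\Phi$. The form $\Phi(\chi_\ell(D\times\PP^1))$ is hyperbolic by the proof of Proposition \ref{prop:bundle}.
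\end{proof}

\subsection{Nodes and pencils}

\begin{prop}\label{prop:node}
Let $\cX$ be a regular scheme, projective and flat over $k[[\tau]]$, of even relative dimension $n\geq2$. Assume that the closed fibre is smooth outside one $k$-rational ordinary double point. Then the residue of $\delta(X_\eta)$ is zero.
\end{prop}

\begin{proof}
Write $\delta(X_\eta)=\delta_0+\qf\tau\delta_1$ with $\delta_0,\delta_1\in\W(k)$. Let $u$ be an indeterminate. Make the base change $k[[\tau]]\to k(u)[[s]]$ given by $\tau=us^2$, and blow up the singular point. The result is a double point degeneration. One component of its closed fibre is the blow-up $\tilde X_0$ of $X_0$ at the node, which is defined over $k$. The other is the smooth quadric $Q_u$ with equation $f(z)=us^2$, where $f$ is the Hessian form. Proposition \ref{prop:dp} gives
$$
\delta_0+\qf u\delta_1=\delta(\tilde X_0)+\delta(Q_u)\quad\text{in }\W(k(u)).
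$$
By Lemma \ref{lm:quadric}, the right-hand side comes from $\W(k)$. Taking residues at $u=0$, we get $\delta_1=0$.
\end{proof}

\begin{num}\textit{Inductive hypothesis}.\label{num:hyp}
Until the end of \S\ref{sec:split}, the field $K$ is infinite and perfect, and $n\geq2$ is even. We assume that $\delta$ vanishes on all $K$-varieties of even dimension less than $n$. Let $\Delta\subset I(K)$ be the subgroup generated by the defects of the $K$-varieties of dimension $n$.
\end{num}

\begin{cor}\label{cor:blowup}
In dimension $n$, the defect vanishes on projective bundles of positive relative dimension. It is invariant under blow-ups with smooth, nowhere dense centres.
\end{cor}

\begin{proof}
The first assertion follows from Proposition \ref{prop:bundle}. For the second, let $Z\subset X$ be the centre and $N$ its normal bundle. The deformation to the normal cone is a double point degeneration of $X$, with components $\mathrm{Bl}_ZX$ and $\PP(N\oplus\cO)$. Apply Proposition \ref{prop:dp}.
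\end{proof}

We call a line bundle \emph{sufficiently ample} if it is a tensor product of at least three very ample line bundles. The sufficiently ample classes form a semigroup which generates the Picard group.

\begin{prop}\label{prop:pencil}
Let $Y$ be a variety of dimension $n+1$, and $L$ a sufficiently ample line bundle on $Y$. Let $D_1$ and $D_2$ be smooth transversal divisors, possibly empty, with $D_1+D_2\in|L|$. Then a general member $D_\infty\in|L|$ satisfies
$$
\delta(D_\infty)=\delta(D_1)+\delta(D_2).
$$
\end{prop}

\begin{proof}
The sections of $L$ generate the $2$-jets at any geometric point, and the $1$-jets at any pair of distinct points. Call a member of $|L|$ \emph{bad} if it has a degenerate singular point or two singular points. By the usual count of conditions, the closure of the bad locus has codimension at least $2$. So the line joining $D_1+D_2$ to a general $D_\infty$ contains no bad member, except possibly $D_1+D_2$. We may also assume that $D_\inf\!ty$ is smooth and transversal to $D_1$, $D_2$ and $D_1\cap D_2$.

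Let $\cX\subset Y\times\PP^1$ be the total space of this pencil, with $D_1+D_2$ as the fibre at $t=0$. The members with $t\neq0$ are smooth along the base locus. Thus $\cX$ is smooth except along $C\times\{0\}$, where $C=D_1\cap D_2\cap D_\infty$. There it has the local equation $xy=tz$. Blow up the Weil divisor $D_1\times\{0\}$, given by $x=t=0$. In the two charts $t=xa$ and $x=tb$, one sees that the new total space is smooth. Its fibre at $0$ is the transversal union of $\mathrm{Bl}_CD_1$ and $D_2$, and the other fibres are unchanged.

By Propositions \ref{prop:dp} and \ref{prop:node}, the defect of the generic fibre has zero residue at every closed point of $\PP^1$. By (W2), it is a constant $\delta_0\in\W(K)$. Applying Proposition \ref{prop:dp} at $\infty$ and at $0$, we find
$$
\delta(D_\infty)=\delta_0=\delta(\mathrm{Bl}_CD_1)+\delta(D_2).
$$
We conclude by Corollary \ref{cor:blowup}.
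\end{proof}

\section{The quadratic Riemann-Roch theorem}

\subsection{The defect as a characteristic number}\label{sec:split}

We write Picard groups additively. Products of classes are taken in the symmetric algebra of the Picard group.

\begin{prop}\label{prop:theta}
For each variety $Y$ of dimension $n+c$, with $c\geq0$, there is a morphism
$$
\theta_Y:\Sym^c\Pic(Y)\to\Delta,
$$
and these morphisms have the following properties.
\begin{enumerate}
\item If $c=0$, then $\theta_Y(1)=\delta(Y)$.
\item If $D\subset Y$ is a smooth divisor, then $\theta_Y([D]\cdot y)=\theta_D(y|_D)$.
\item If $\pi:Y'\to Y$ is a blow-up with smooth, nowhere dense centre, then $\theta_{Y'}(\pi^*y)=\theta_Y(y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $c=1$, and let $L$ be sufficiently ample. Proposition \ref{prop:pencil} with $D_2=\varnothing$ shows that any two smooth members of $|L|$ have the same defect as a common general member. Call this value $\theta_Y(L)$. The same proposition shows that $\theta_Y$ is additive on sufficiently ample classes, so it extends to $\Pic(Y)$. For a smooth divisor $D$, choose $L$ such that $L$ and $L+[D]$ are sufficiently ample. Then $\theta_Y(L+[D])=\theta_Y(L)+\delta(D)$, which proves (2).

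For general $c$ and sufficiently ample $L_1,\dots,L_c$, we put
$$
\theta_Y(L_1\cdots L_c)=\delta(D_1\cap\dots\cap D_c),
$$
where the $D_i\in|L_i|$ are smooth and transversal. By the case $c=1$, this value is unchanged when we replace one $D_i$ by another member transversal to the remaining ones. By Bertini's theorem, any two choices are connected by such replacements, through a general third choice. So the value is well defined and symmetric. It is additive in each $L_i$ by the case $c=1$, and therefore extends to $\Sym^c\Pic(Y)$.

To prove (2) and (3), we may assume that $y$ is a product of sufficiently ample classes. For (2), cut by general members of these classes, transversal to $D$, and apply the case $c=1$. For (3), take general members $D_i$ transversal to the centre. The preimage of $D_1\cap\dots\cap D_i$ is then its blow-up along a smooth centre, and is a divisor of class $\pi^*L_i$ in the preceding preimage. We conclude by (2) and Corollary \ref{cor:blowup}.
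\end{proof}

\begin{prop}\label{prop:split}
Let $X$ be a variety of dimension $n$, and $E$ a vector bundle of rank $r+1$ on $X$. If $\xi$ is the class of $\cO(1)$ on $\PP(E)$, then $\theta_{\PP(E)}(\xi^r)=\delta(X)$.
\end{prop}

\begin{proof}
We first split $E$ by blowing up, following Kleiman \cite{Kl}. Twist $E$ by an ample line bundle so that its sections generate its $1$-jets. A general section is then transversal to the zero section. After blowing up its zero locus, the pullback of $E$ has a line subbundle. We repeat this with the quotient. Neither side of the formula changes, by Corollary \ref{cor:blowup} and Proposition \ref{prop:theta}(3). So we may assume that there is a complete flag $E_1\subset\dots\subset E_{r+1}=E$.

We omit pullbacks from $X$ in the notation. Let $L_i$ be the class of $E_{i+1}/E_i$. Then $\PP(E_i)$ is a smooth divisor of class $\xi+L_i$ in $\PP(E_{i+1})$. Let $0\leq j\leq r$, and let $Z\subset X$ be a general complete intersection of very ample classes $M_1,\dots,M_j$. Proposition \ref{prop:theta}(2) gives
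\begin{equation}\label{eq:flag}
\theta_{\PP(E)}\Big(M_1\cdots M_j\prod_{i=j+1}^r(\xi+L_i)\Big)=\delta\big(\PP(E_{j+1}|_Z)\big).
\end{equation}
For $j\geq1$ the right-hand side vanishes by Corollary \ref{cor:blowup}. By linearity, the left-hand side then vanishes for all classes $M_i\in\Pic(X)$. A descending induction on $j$ shows that
$$
\theta_{\PP(E)}(M_1\cdots M_j\,\xi^{r-j})=0\qquad\text{for all }j\geq1.
$$
For $j=0$, formula \eqref{eq:flag} now reads $\theta_{\PP(E)}(\xi^r)=\delta(\PP(E_1))=\delta(X)$.
\end{proof}

\subsection{Vanishing of the defect}

\begin{thm}[quadratic Riemann-Roch formula]\label{thm:main}
For any field $K$ of characteristic prime to $2\ell$, and any variety $X/K$ of dimension $n=2m$, one has in $\GW(K)$:
$$
\Phi(\chi_\ell(X))=\qf{(-1)^m}\chi(X/K).
$$
\end{thm}

\begin{proof}
By (W1), we may replace $K$ by the perfect closure of $K(T)$, and so assume that $K$ is infinite and perfect. We argue by induction on $n$, the case $n=0$ being known. We are then in the situation of \ref{num:hyp}.

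Let $\tilde Y$ be the blow-up of $X\times X$ along the diagonal, and $E=\PP(T_X)$ its exceptional divisor. The involution exchanging the factors has fixed locus $E$. Since $2$ is invertible, the quotient $Y$ is a variety of dimension $2n$, and $\tilde Y\to Y$ is a double cover branched along a smooth divisor isomorphic to $E$. The class of this branch divisor is $2\lambda$, for a class $\lambda\in\Pic(Y)$ whose pullback to $\tilde Y$ is $[E]$. In particular $\lambda|_E=-\xi$. By Propositions \ref{prop:split} and \ref{prop:theta}(2),
$$
(-1)^{n-1}\delta(X)=\theta_E\big((\lambda|_E)^{n-1}\big)=\theta_Y(2\lambda\cdot\lambda^{n-1})=2\,\theta_Y(\lambda^n).
$$
This holds for every $X$ of dimension $n$, so $\Delta=2\Delta$. As $2\in I(K)$, the group $\Delta$ lies in every power of $I(K)$. It is zero by (W3).
\end{proof}

\subsection{Examples and optimality}

\begin{cor}\label{cor:level}
Assume that $G_K$ acts trivially on $\mu_\ell$ and on $H^*(X_{\bar K},\FF)$. Then, for some $u\in\{1,2\}$,
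$$
\qf{(-1)^m}\chi(X/K)=(e(X)-1)\qf1+\qf u.
$$
If moreover $K$ contains an algebraically closed field, then $H^n_{dR}(X/K)$ has an orthonormal basis.
\end{cor}

\begin{proof}
The class $\chi_\ell(X)$ comes from $\GW(\FF)$, so it has the form $(e(X)-1)\qf1+\qf u$. Apply $\Phi$. In the last case $-1$ and $2$ are squares in $K$, so the Witt class of $H^n_{dR}(X/K)$ is $0$ or $\qf1$.
\end{proof}

\begin{ex}
Take $\ell=3$. Let $X$ be a geometrically connected surface with $H^1(X_{\bar K},\FF_3)=0$, such as a K3 surface or a smooth surface in $\PP^3$. Let $V$ be $H^2(X_{\bar K},\mu_3)$ with the opposite of the cup product. Then $\chi_3(X)=[V]+\Hyp\FF(1)$. By Proposition \ref{prop:tate}, the theorem reads
$$
[H^2_{dR}(X/K)]=\qf{1,2}-\Phi(V)\quad\text{in }\W(K).
$$
For $X=\PP^2$ one has $\Phi(V)=\qf2$, and we recover the form $\qf1$.
\end{ex}

\begin{prop}\label{prop:sharp}
Let $K=\QQ(a,b)$, with $a$ and $b$ indeterminates. There are varieties $X$ and $X'$ of dimension $0$ over $K$ with the following properties.
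\begin{enumerate}
\item One has $\chi(X/K)\neq\chi(X'/K)$.
\item These two forms have the same total Stiefel-Whitney class.
\item For every prime $\ell\equiv\pm1\pmod8$, the orthogonal representations $H^0(X_{\bar K},\ZZ_\ell)$ and $H^0(X'_{\bar K},\ZZ_\ell)$ are isometric.
\end{enumerate}
\end{prop}

\begin{proof}
Take
$$
X=\Spec\big(K(\sqrt a,\sqrt b)\times K\times K\big),\qquad
X'=\Spec\big(K(\sqrt a)\times K(\sqrt b)\times K(\sqrt{ab})\big).
$$
Put $\varphi=\qf{1,a,b,ab}$. Since $\qf{2,2}\simeq\qf{1,1}$, the two trace forms are $\varphi\perp\qf{1,1}$ and $\qf2\varphi\perp\qf{1,1}$. Their difference $\qf{1,-2}\cdot\qf{1,a}\cdot\qf{1,b}$ is non-zero, as one sees by taking residues in $a$ and $b$. This proves (1).

In mod $2$ Galois cohomology one has $(2)^2=0$. Hence
$$
w(\qf2\varphi)=w(\varphi)+(2)\big(w_1(\varphi)+w_3(\varphi)\big).
$$
Here $w_1(\varphi)=0$ and $w_3(\varphi)=(a)(b)\big((a)+(b)\big)=0$, which proves (2).

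For odd $\ell$, both permutation modules over $\ZZ_\ell$ are orthogonal sums of the lines $1,1,1,\sigma_a,\sigma_b,\sigma_{ab}$. Each line carries the form $\qf1$ for $X$, and the form $\qf2$ for $X'$. If $\ell\equiv\pm1\pmod8$, then $2$ is a square in $\ZZ_\ell$, and (3) follows.
\end{proof}

\begin{rem}
Multiplying $X$ and $X'$ by $\PP^{2m}$ gives examples of (1) and (3) in every even dimension. So the primes $\ell\equiv\pm3\pmod8$ are exactly the odd primes for which $\chi_\ell(X)$ always determines $\chi(X/K)$. We have not treated $\ell=2$, nor proper varieties which are not projective.
\end{rem}

\begin{thebibliography}{LPS}

\bibitem[BK]{BK} A.~J. Berrick and M.~Karoubi, \emph{Hermitian K-theory of the integers}, Amer. J. Math. \textbf{127} (2005).

\bibitem[CF]{CF} R.~Carter and P.~Fong, \emph{The Sylow $2$-subgroups of the finite classical groups}, J. Algebra \textbf{1} (1964).

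\bibitem[DF]{DF} F.~D\'eglise and J.~Fasel, \emph{Quadratic Riemann-Roch formulas}, arXiv preprint, March 2024.

\bibitem[Fr]{Fr} A.~Fr\"ohlich, \emph{Orthogonal representations of Galois groups, Stiefel-Whitney classes and Hasse-Witt invariants}, J. reine angew. Math. \textbf{360} (1985).

\bibitem[Il]{Il} L.~Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque \textbf{223} (1994).

\bibitem[Ka]{Ka} B.~Kahn, \emph{Classes de Stiefel-Whitney de formes quadratiques et de repr\'esentations galoisiennes r\'eelles}, Invent. Math. \textbf{78} (1984).

\bibitem[Kl]{Kl} S.~Kleiman, \emph{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem[LP]{LP} M.~Levine and R.~Pandharipande, \emph{Algebraic cobordism revisited}, Invent. Math. \textbf{176} (2009).

\bibitem[LPS]{LPS} M.~Levine, S.~Pepin Lehalleur and V.~Srinivas, \emph{Euler characteristics of homogeneous and weighted-homogeneous hypersurfaces}, Adv. Math. \textbf{441} (2024).

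\bibitem[LR]{LR} M.~Levine and A.~Raksit, \emph{Motivic Gau\ss-Bonnet formulas}, Algebra Number Theory \textbf{14} (2020), arXiv:1808.08385.

\bibitem[Me]{Me} A.~Merkurjev, \emph{Steenrod operations and degree formulas}, J. reine angew. Math. \textbf{565} (2003).

\bibitem[Mu]{Mu} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[PP]{PP} J.~Pajwani and A.~P\'al, \emph{An arithmetic Yau-Zaslow formula}, arXiv:2210.15788.

\bibitem[Qu]{Qu} D.~Quillen, \emph{Elementary proofs of some results of cobordism theory using Steenrod operations}, Adv. Math. \textbf{7} (1971).

\bibitem[Ro]{Ro} M.~Rost, \emph{A descent property for Pfister forms}, J. Ramanujan Math. Soc. \textbf{14} (1999).

\bibitem[Sa1]{Sa1} T.~Saito, \emph{Jacobi sum Hecke characters, de Rham discriminant, and the determinant of $\ell$-adic cohomologies}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem[Sa2]{Sa2} T.~Saito, \emph{The second Stiefel-Whitney class of $\ell$-adic cohomology}, arXiv:1012.1922.

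\bibitem[Sch]{Sch} W.~Scharlau, \emph{Quadratic and hermitian forms}, Grundlehren der mathematischen Wissenschaften \textbf{270}, Springer, 1985.

\bibitem[Se]{Se} J.-P.~Serre, \emph{L'invariant de Witt de la forme $\mathrm{Tr}(x^2)$}, Comment. Math. Helv. \textbf{59} (1984).

\end{thebibliography}

\end{document}
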